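\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}^\sharp}
\newcommand{\nV}{\nabla_{\mathbb{V}}}
\newcommand{\nH}{\nabla_{\mathbb{H}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lin}{Lin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
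\numberwithin{equation}{section}

\begin{document}

\title[Global uniqueness in the holonomy inverse problem]{Global uniqueness and non-uniqueness in the holonomy inverse problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed Anosov manifold of dimension $\geq 3$. The primitive trace map sends a unitary connection to the traces of its holonomies along primitive closed geodesics. Ceki\'c and Lefeuvre proved that it is locally injective near generic connections, and conjectured that it is injective in odd dimensions.

We prove that it is globally injective on an open and dense subset of the moduli space, in every rank, and that a generic connection is determined by its traces among all connections on all bundles. The same holds for every connection whose curvature is below an explicit and sharp threshold; in particular, transparent connections are trivial. We also disprove the conjecture: on every such manifold, the map is constant along a non-trivial curve.

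The main new tool is a non-Abelian Pestov identity, obtained from a Chern--Simons form, which involves the curvature of only one of the two connections being compared.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Primitive trace map, generic global injectivity}

Throughout the paper, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n \geq 3$ whose geodesic flow on the unit tangent bundle $SM$ is Anosov. This includes all negatively curved manifolds. For a Hermitian vector bundle $\E \to M$, write $\mc{A}_\E$ for the affine space of smooth unitary connections and $\A_\E$ for its quotient by the gauge group. Let $\A$ be the disjoint union of the $\A_\E$ over all isomorphism classes of bundles of all ranks. It carries the quotient $C^k$-topologies, $k \leq \infty$. If $\mc{C}^\sharp$ is the set of oriented primitive closed geodesics, the \emph{primitive trace map} of Ceki\'c and Lefeuvre \cite{CL1} is
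\[
\T : \A \to \ell^\infty(\mc{C}^\sharp), \qquad \T([\nabla]) := \big(\Tr \mathrm{Hol}_\nabla(\gamma)\big)_{\gamma \in \mc{C}^\sharp}.
\]

The main theorem of \cite{CL1} states that every point of an open and dense subset of $\A_\E$ has a $C^N$-neighbourhood, $N \gg 1$, on which $\T$ is injective. Our main result removes the locality. We say that $\fa \in \A$ is \emph{rigid} if no other point of $\A$ has the same image under $\T$.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed Anosov manifold of dimension $\geq 3$.
\begin{enumerate}
\item The map $\T$ is injective on a subset of $\A$ which is open in the $C^1$-topology and dense in the $C^\infty$-topology.
\item The set of rigid points contains a countable intersection of $C^1$-open, $C^\infty$-dense sets. In particular, it is $C^\infty$-dense in $\A$.
\item If $(M,g)$ has negative sectional curvature, the set of rigid points contains a subset of $\A$ which is open and dense in the $C^\infty$-topology.
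\end{enumerate}
\end{theorem}

Earlier global results put a restriction on both connections. Injectivity is known among line bundles \cite{Pat09}, among sums of line bundles and among flat bundles \cite[\S5.2]{CL1}. In negative curvature, it is known among bundles of rank at most $q(n-1)/2$, where $q(n-1) \leq n-1$ is the least dimension of a sphere receiving a non-constant polynomial map from $\Ss^{n-1}$ \cite[Theorem 4.5]{CL4}. Also in negative curvature, $\T$ separates the two members of a generic \emph{pair} of connections \cite[\S5.2.3]{CL1}, which does not imply injectivity on any open set. The local theorem was made quantitative in \cite{CL5}.

\subsection{Connections with small curvature}

There is also an explicit criterion for rigidity. Let $\kappa$ be the largest constant such that
\begin{equation}\label{eq:kappa}
\int_\R \big(|\dot Y|^2 - \langle R(Y,\dot\gamma)\dot\gamma, Y\rangle\big)\, dt \geq \kappa \int_\R |Y|^2\, dt
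\end{equation}
for all unit speed geodesics $\gamma$ and all compactly supported normal fields $Y$ along $\gamma$. Then $\kappa > 0$, see \S\ref{ss:pestov}. If the sectional curvature is $\leq -\kappa_0$, then $\kappa \geq \kappa_0$, and $\kappa = 1$ on hyperbolic manifolds. We measure the curvature $F$ of a connection by
\[
\|F\|_\infty^2 := \sup \sum_{j=2}^n |F(e_1,e_j)\zeta|^2,
\]
the supremum running over all $x \in M$, orthonormal bases $(e_j)$ of $T_xM$ and unit vectors $\zeta \in \E_x$.

\begin{theorem}\label{thm:small}
On a closed Anosov manifold of dimension $n \geq 3$, every unitary connection with
\[
\|F\|_\infty < \tfrac12 \kappa \sqrt{n-1}
\]
is rigid. In no dimension can the factor $\tfrac12$ be replaced by a larger one.
\end{theorem}

In \cite[\S5.2.3]{CL1}, the manifold is negatively curved and \emph{both} connections must have curvature below $\frac14\kappa_0\sqrt{n-1}$. Theorem \ref{thm:small} applies to the trivial connection. Hence \emph{a transparent connection}, namely one with trivial holonomy along all closed geodesics, \emph{is gauge-equivalent to the trivial connection}. This was known near the trivial connection \cite[\S5.1]{CL1} and, in negative curvature, in the absence of twisted conformal Killing tensors \cite[Theorem 9.2]{GPSU}; see \cite{Pat13} for a survey of the problem. It is false on surfaces \cite{Pat09}.

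\subsection{Failure of injectivity}

The map $\T$ is known not to be injective on certain even-dimensional manifolds \cite{Pat09}, \cite[Proposition 4.2]{CL4}. It was conjectured in \cite[\S1.2]{CL1} to be injective whenever $n \geq 3$ is odd. This is never the case, so the exceptional set in Theorem \ref{thm:main} cannot be removed.

\begin{theorem}\label{thm:counter}
Let $(M,g)$ be any closed Anosov manifold of dimension $n \geq 3$.
\begin{enumerate}
\item The map $\T$ is not injective on any $C^\infty$-neighbourhood of the Levi-Civita connection of $TM \otimes \C$. If $M$ is spin, the same is true for the spinor bundle.
\item On $(TM \oplus TM \oplus \R) \otimes \C$, there is a smooth path of pairwise inequivalent unitary connections along which $\T$ is constant.
\end{enumerate}
\end{theorem}

On an orientable $3$-manifold the spinor bundle is $M \times \C^2$, so injectivity fails in the lowest possible rank.

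\subsection{Inverse spectral problem}

Say that the length spectrum is \emph{simple} if closed geodesics of equal length coincide up to orientation. A connection $\fa$ and its complex conjugate $\overline{\fa}$ have anti-unitarily equivalent Laplacians $\nabla^*\nabla$, so the spectrum cannot tell them apart. Generically, this is the only ambiguity.

\begin{corollary}\label{cor:spectral}
Let $(M,g)$ be a closed Anosov manifold of dimension $\geq 3$ with simple length spectrum. For $\fa$ in a $C^\infty$-residual subset of $\A$, the only points of $\A$ whose connection Laplacian has the same spectrum as that of $\fa$ are $\fa$ and $\overline{\fa}$. In negative curvature, this subset can be taken open and dense.
\end{corollary}

\subsection{Strategy of proof}

By the Liv\v{s}ic theorem of \cite{CL1}, two connections $\nabla,\nabla'$ with the same traces are conjugated along the geodesic flow by a unitary map $u(x,v)$ on $SM$. One has to show that $u$ does not depend on $v$, knowing nothing about $\nabla'$.

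\begin{enumerate}
\item \textbf{A one-sided energy identity.} The Pestov identity for $u$ contains the difference of the two curvatures. Identities of this type go back to Vertgeim \cite{Ver} and Sharafutdinov \cite{Sha}; we use the version of \cite{GPSU}. For $n \geq 3$, the transgression form of Chern and Simons \cite{CS} gives a second identity, which contains their sum. Together they eliminate $\nabla'$.

\item \textbf{Oscillating perturbations.} If $u$ depends on $v$, there is an infinite-dimensional space of perturbations of $\nabla$ which $\nabla'$ can follow only up to finitely many parameters. A counting argument then gives the first two parts of Theorem \ref{thm:main}.

\item \textbf{A bound on the degree.} In negative curvature, $u$ is polynomial in $v$ by \cite{GPSU}. We bound its degree in terms of $\nabla$ alone. Rigidity then follows from an open condition on a finite jet of $\nabla$ at one point.
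\end{enumerate}

\subsection{Organization of the paper}

Section \ref{sec:tools} contains the linear estimates and Section \ref{sec:identity} the energy identity. Section \ref{sec:generic} treats generic connections on Anosov manifolds, and Section \ref{sec:negative} the negatively curved case. The results of the introduction are proved in Section \ref{sec:proofs}.

\subsection{Perspectives}

We do not know whether Theorem \ref{thm:main}(3) holds on all Anosov manifolds. Our proof uses the finite degree theorem, whose extension to that setting is listed as an open question in \cite{GPSU}. We also leave open the classification of non-rigid connections. The examples of Theorem \ref{thm:counter} are not claimed to be isospectral.

\section{Setting up the tools}\label{sec:tools}

\subsection{Calculus on the sphere and frame bundles}

Let $\mc{V} \to M$ be a Hermitian bundle with a unitary connection $\nabla$ of curvature $F$. We pull it back, without changing its name, to $SM$ and to the orthonormal frame bundle $FM$. We write $D$ for the pullback connection and $\X := D_X$, where $X$ is the geodesic vector field. Homomorphisms carry the Hilbert--Schmidt norm, the spheres $S_xM$ have mass one, and $\|\cdot\|$ is the $L^2$-norm.

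If $w$ is a section over $SM$, we denote by $\overline{w}$ its fibrewise mean. Parallel transport acts isometrically on the spheres, so
\begin{equation}\label{eq:mean}
\nabla_y \overline{w} = \overline{D_{y^h} w},
\end{equation}
where $y^h$ is the horizontal lift of $y \in TM$. We call $w$ \emph{linear} if $w(x,v) = b_x(v)$ for a $\mc{V}$-valued $1$-form $b$.

On $FM$, let $X_a$ be the horizontal lift of $e_a$, and let $V_{ab}$ be the vertical field with $V_{ab}e_c = \delta_{ac}e_b - \delta_{bc}e_a$. These fields act on sections through $D$. With $F_{ab} := F(e_a,e_b)$ and $R_{abpq} := \langle R(e_a,e_b)e_p,e_q\rangle$, the structure equations give, for $j \geq 3$,
\begin{equation}\label{eq:structure}
[V_{ab},X_c] = \delta_{ac}X_b - \delta_{bc}X_a, \quad [X_a,X_b] = F_{ab} - \tfrac12\sum_{p,q} R_{abpq}V_{pq}, \quad [V_{1j},V_{2j}] = V_{12}.
\end{equation}
Sections over $SM$ lift to $FM$ by $v = e_1$. Let $\mc{N} \to SM$ be the bundle with fibre $v^\perp$, and define sections of $\mc{N} \otimes \mc{V}$ by
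\[
\nV w := \sum_{j \geq 2} e_j \otimes V_{1j}w, \qquad \nH w := \sum_{j \geq 2} e_j \otimes X_jw, \qquad \mc{F}w := \sum_{j \geq 2} e_j \otimes F_{1j}w.
\]
Letting $R$ act on $\mc{N}$ by $y \mapsto R(y,v)v$, we get from \eqref{eq:structure}
\begin{equation}\label{eq:comm}
\nV\X - \X\nV = \nH, \qquad \X\nH - \nH\X = R\nV + \mc{F}.
\end{equation}

\subsection{Linear estimates}\label{ss:pestov}

For a section $Z$ of $\mc{N} \otimes \mc{V}$, set $Q(Z) := \|\X Z\|^2 - \langle RZ,Z\rangle$. The twisted Pestov identity \cite[Proposition 3.3]{GPSU} states that for smooth $w$,
\begin{equation}\label{eq:pestov}
\|\nV\X w\|^2 - (n-1)\|\X w\|^2 = Q(\nV w) - \langle \mc{F}w,\nV w\rangle.
\end{equation}
The left-hand side does not change if a linear section is added to $\X w$, since linear sections form the eigenspace of $\nV^*\nV$ for the eigenvalue $n-1$.

We recall why $Q$ is positive, see \cite[Theorem 7.2]{PSU}. The stable and unstable bundles are the graphs of continuous symmetric endomorphisms $U^\pm$ of $\mc{N}$, with $U^+ - U^-$ invertible and
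\begin{equation}\label{eq:riccati}
\dot U^\pm + (U^\pm)^2 + R = 0
\end{equation}
along geodesics \cite{Ebe,Kli}. The left-hand side of \eqref{eq:kappa} equals $\int |\dot Y - U^\pm Y|^2\,dt$ for both signs, so $\kappa > 0$. Now apply \eqref{eq:kappa} to the components of $Z$ in a parallel frame of $\mc{V}$ along a geodesic, multiplied by a cutoff $\chi(t/T)$. Integrating over the initial conditions and letting $T \to \infty$ gives
\begin{equation}\label{eq:coercive}
Q(Z) \geq \kappa\|Z\|^2, \qquad \text{hence} \qquad \|Z\|^2 + \|\X Z\|^2 \leq C\,Q(Z).
\end{equation}

\begin{lemma}\label{lem:linear}
There is $C = C(M,g)$ such that for all $w \in C^\infty(SM,\mc{V})$:
\begin{enumerate}
\item if $\overline{w} = 0$ and $\X w - f$ is linear, then $\|Dw\| \leq C\big(\|f\| + \|\nV f\| + \|F\|_\infty\|w\|\big)$;
\item if $\X w = 0$, then $\|Dw\|_{L^\infty} \leq C\|F\|_\infty\|w\|_{L^\infty}$.
\end{enumerate}
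\end{lemma}

\begin{proof}
(1) By \eqref{eq:pestov}, $Q(\nV w) \leq \|\nV f\|^2 + \|F\|_\infty\|w\|\|\nV w\|$. With \eqref{eq:coercive}, this bounds $\nV w$ and $\X\nV w$ as required. Write $\X w = f + b(v)$. By \eqref{eq:comm}, $\nH w = b|_{v^\perp} + \nV f - \X\nV w$. Thus $D_{y^h}w = b(y) + \varrho(y)$ for all $y \in T_xM$, where $\|\varrho\| \leq \|f\| + \|\nV f\| + \|\X\nV w\|$. Taking the mean and using \eqref{eq:mean} gives $b = -\overline{\varrho}$. This bounds the horizontal derivatives.

(2) By \eqref{eq:comm}, $Z := \nV w$ satisfies $\X Z = -\nH w$ and $\X^2Z + RZ = -\mc{F}w$. If $J$ is a normal Jacobi field along a geodesic, the covariant derivative of the $\mc{V}$-valued Wronskian $g(\X Z,J) - g(Z,\dot J)$ is therefore $-g(\mc{F}w,J)$. Integrate over $[0,\infty)$ if $J$ is stable and over $(-\infty,0]$ if $J$ is unstable. This bounds the Wronskian at time $0$ by $C\|F\|_\infty\|w\|_{L^\infty}(|J(0)| + |\dot J(0)|)$. The stable and unstable bundles are uniformly transverse and span all normal Jacobi fields, so $Z$ and $\X Z$ obey the claimed bound.
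\end{proof}

The next two lemmas exploit the fact that $\X$ is not elliptic.

\begin{lemma}\label{lem:test}
Let $U \subset M$ be open and let $\phi$ be a smooth real function without critical points on the closure of $U$. There is $C_\phi$, independent of $(\mc{V},\nabla)$, with the following property. Let $w \in H^1(SM,\mc{V})$ be such that $\X w - f$ is linear. Let $\psi$ be a smooth section, compactly supported over $U$ and orthogonal to the linear sections on each sphere. Then for all $\eta \in C^\infty(\R,\C)$,
\[
|\langle f,\eta(\phi)\psi\rangle| \leq C_\phi\Big(\|Dw\|\,\|\eta(\phi)(X\phi)\psi\| + \|w\|\,\big\|\eta(\phi)(|\psi| + |D\psi|)\big\|\Big).
\]
\end{lemma}

\begin{proof}
The left-hand side is $|\langle \X w,\eta(\phi)\psi\rangle|$. Write $X = (X\phi)N + Y$, where $N$ is the horizontal lift of $\operatorname{grad}\phi/|d\phi|^2$. Then $Y\phi = 0$. Estimate the term containing $N$ directly, and integrate by parts in the term containing $Y$. No derivative falls on $\eta$.
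\end{proof}

Let $\Lin$ be the space of restrictions to $\Ss^{n-1}$ of linear forms on $\R^n$, and let $\xi \neq 0$ be a real linear form. The Riesz representation theorem shows that for $f \in L^2(\Ss^{n-1})$,
\begin{equation}\label{eq:riesz}
|\langle f,\rho\rangle| \leq C\|\xi\rho\| \ \text{ for all smooth } \rho \perp \Lin \quad \Longrightarrow \quad f \in \xi L^2 + \Lin.
\end{equation}

\begin{lemma}\label{lem:sphere}
Let $f \in H^1(\Ss^{n-1})$. If $\ell f \in \xi L^2 + \Lin$ for all linear forms $\ell$ and all $\xi$ in a dense set, then $f$ is constant.
\end{lemma}

\begin{proof}
A function in $H^1 \cap \xi L^2$ has zero trace on the equator $\{\xi = 0\}$, because its traces on the parallels $\{\xi = t\}$ are $L^2$-continuous in $t$ and $t^{-2}$ is not integrable. As $n \geq 3$, we can pick $\ell_1,\ell_2$ which are independent on $\ker\xi$. On the equator, $\ell_if = \ell_i'$ with $\ell_i'$ linear. Hence $\ell_1\ell_2' = \ell_2\ell_1'$ as polynomials on $\ker\xi$, so $\ell_1$ divides $\ell_1'$ and the trace of $f$ is constant. By continuity of traces, $f$ is constant on every equator. Averaging the Dirichlet energy over all equators gives $df = 0$.
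\end{proof}

\subsection{Conjugacies}

Given $(\E,\nabla)$ and $(\E',\nabla')$ with curvatures $F$ and $F'$, we equip $\Hom(\E,\E')$ with the induced connection. Its curvature is $u \mapsto F'u - uF$.

\begin{definition}
A \emph{conjugacy} from $\nabla$ to $\nabla'$ is a section $u \in C^\infty(SM,\Hom(\E,\E'))$ with values in unitary isomorphisms such that $\X u = 0$. It is \emph{trivial} if it does not depend on $v$.
\end{definition}

A trivial conjugacy is the same as a gauge equivalence. A conjugacy intertwines the parallel transports along geodesics, so it forces the traces to agree. The converse is the exact Liv\v{s}ic theorem of Ceki\'c and Lefeuvre.

\begin{theorem}[{\cite[Theorem 1.3]{CL1}}]\label{thm:livsic}
If $\T([\nabla]) = \T([\nabla'])$, there is a conjugacy from $\nabla$ to $\nabla'$. In particular, the two bundles have the same rank.
\end{theorem}

Thus $[\nabla]$ is rigid as soon as all conjugacies from $\nabla$ are trivial. To compare conjugacies with different targets, we use
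\[
K_u(x,v,v') := u(x,v')^{-1}u(x,v) \in \mathrm{U}(\E_x).
\]
This is a section of $\End\E$ over $SM \times_M SM$, equal to $1$ if and only if $u$ is trivial.

\section{A non-Abelian Pestov identity}\label{sec:identity}

We write $u\mc{F} := \sum_{j \geq 2} e_j \otimes uF_{1j}$ and $\mc{F}'u := \sum_{j \geq 2} e_j \otimes F'_{1j}u$.

\begin{theorem}\label{thm:identity}
Every conjugacy $u$ from $\nabla$ to $\nabla'$ satisfies
\[
Q(\nV u) = -2\langle u\mc{F},\nV u\rangle.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:pestov}, $Q(\nV u) = \langle \mc{F}'u - u\mc{F},\nV u\rangle$. So it suffices to prove
\begin{equation}\label{eq:cs}
\langle \mc{F}'u + u\mc{F},\nV u\rangle = 0.
\end{equation}
Let $\pi : SM \to M$ be the projection and $\beta := u^{-1}Du$, a skew-Hermitian $1$-form with $\beta(X) = 0$. The connections $\pi^*\nabla$ and $\pi^*\nabla + \beta = u^{-1}(\pi^*\nabla')u$ have curvatures $\Omega_0 = \pi^*F$ and $\Omega_1 = u^{-1}(\pi^*F')u$. Their Chern--Simons form
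\[
\tau := \Tr\big(\beta \wedge (\Omega_0 + \Omega_1) - \tfrac13\beta \wedge \beta \wedge \beta\big)
\]
satisfies $d\tau = \Tr(\Omega_1 \wedge \Omega_1) - \Tr(\Omega_0 \wedge \Omega_0)$, which is the pullback of a form on $M$.

Let $\alpha$ be the Liouville form. We claim that the top degree form $d\tau \wedge \alpha \wedge (d\alpha)^{n-3}$ vanishes. Evaluate it on a basis containing $n-1$ vertical vectors. The form $d\tau \wedge \alpha$ is annihilated by each of them. Since $d\alpha$ vanishes on pairs of vertical vectors, $(d\alpha)^{n-3}$ can absorb at most $n-3$ of them. This proves the claim. By Stokes' theorem and $\iota_Xd\alpha = 0$,
\[
0 = \int_{SM} \tau \wedge (d\alpha)^{n-2} = \int_{SM} \alpha \wedge \iota_X\tau \wedge (d\alpha)^{n-2}.
\]
The vertical and horizontal lifts $e_j^v,e_j^h$ of an orthonormal basis of $v^\perp$ form a symplectic basis of $\ker\alpha$. The last integrand is therefore a fixed non-zero multiple of $\sum_j \tau(X,e_j^v,e_j^h)$ times the Liouville volume form. As $\beta(X) = 0$ and the $\Omega_i$ are annihilated by vertical vectors,
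\[
\tau(X,e_j^v,e_j^h) = -\Tr\big(\beta(e_j^v)\,(\Omega_0 + \Omega_1)(X,e_j^h)\big) = \langle uF_{1j} + F'_{1j}u, V_{1j}u\rangle
\]
pointwise. This proves \eqref{eq:cs}.
\end{proof}

\begin{corollary}\label{cor:apriori}
Let $u$ be a conjugacy from $\nabla$ to any connection. Then:
\begin{enumerate}
\item $Q(\nV u) \leq 2\|F\|_\infty\|u - \overline{u}\|\,\|\nV u\|$;
\item $\|Du\| \leq C\|F\|_\infty\|u - \overline{u}\|$, with $C = C(M,g)$;
\item $\det K_u = 1$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\omega$ is a $2$-form on $T_xM$, the vector field $\sum_j \omega(v,e_j)e_j$ on $S_xM$ is an infinitesimal rotation, hence divergence free. So $\langle \overline{u}\mc{F},\nV u\rangle = 0$, and (1) follows from Theorem \ref{thm:identity}. Since $\X u = 0$ and $\nH u = -\X\nV u$, (2) follows from (1) and \eqref{eq:coercive}.

For (3), note that $\det u$ is a conjugacy between line bundles, so we may assume that the rank is one. The sphere $S_xM$ is simply connected, so $u = e^{i\vartheta}$ on it in unit bases of $\E_x$ and $\E'_x$. The integral of $\langle u\mc{F},\nV u\rangle = \langle \mc{F},i\nV\vartheta\rangle$ over $S_xM$ vanishes for the same reason as above. Hence $Q(\nV u) = 0$ and $u$ is trivial.
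\end{proof}

\section{Conjugacies from generic connections}\label{sec:generic}

Fix $\E$ and $\Lambda > 0$. Let $\mc{B}_\Lambda \subset \mc{A}_\E$ be the set of connections which admit a non-trivial conjugacy to some $(\E',\nabla')$ with $\|F'\|_\infty \leq \Lambda$. We call a subset of $\mc{A}_\E$ \emph{thin} if its $C^1$-closure has empty interior in the $C^\infty$-topology. A finite union of thin sets is thin. The aim of this section is to prove:

\begin{prop}\label{prop:thin}
The set $\mc{B}_\Lambda$ is thin.
\end{prop}

\subsection{The linearized problem}

We call $\nabla$ \emph{infinitesimally rigid} if the space
\[
\mc{Z}(\nabla) := \{w \in H^1(SM,\End\E) \mid \overline{w} = 0,\ \X w \text{ is linear}\}
\]
is zero. This is a variant of the conditions (A) and (B) of \cite{CL1}, which were shown to be generic in \cite{CL2,CL3} by microlocal methods. We give a direct proof of the version we need.

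\begin{lemma}\label{lem:infinitesimal}
Infinitesimally rigid connections form a $C^0$-open and $C^\infty$-dense subset of $\mc{A}_\E$.
\end{lemma}

\begin{proof}
Let $\mc{D} := \{w \in H^1 \mid \overline{w} = 0,\ \nV\X w \in L^2\}$, with the graph norm. Let $\mc{Y}$ be the quotient of $\{f \in L^2 \mid \nV f \in L^2\}$ by the linear sections. These Hilbert spaces do not depend on $\nabla$, up to equivalent norms. The operator $\X$ induces $T_\nabla : \mc{D} \to \mc{Y}$, with kernel $\mc{Z}(\nabla)$, and $T_{\nabla+B} - T_\nabla = [B(v),\cdot\,]$ has norm $O(\|B\|_{C^0})$. Smooth sections are dense in $\mc{D}$ by Friedrichs' lemma. So Lemma \ref{lem:linear}(1) holds on $\mc{D}$ and gives
\[
\|w\|_{\mc{D}} \leq C(\|T_\nabla w\|_{\mc{Y}} + \|w\|).
\]
By Rellich's theorem, $T_\nabla$ has closed range and finite-dimensional kernel. Hence $\dim\mc{Z}(\nabla)$ is upper semicontinuous in the $C^0$-topology, which proves openness.

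In a given non-empty $C^\infty$-open set, choose $\nabla$ minimizing $\dim\mc{Z}(\nabla)$, and let $w_0 \in \mc{Z}(\nabla)$. We show that $w_0 = 0$. Let $B$ be a smooth skew-Hermitian $1$-form. A unit vector of $\mc{Z}(\nabla + tB)$ is at distance $O(t)$ from $\mc{Z}(\nabla)$. So for small $t$ the orthogonal projection $\mc{Z}(\nabla + tB) \to \mc{Z}(\nabla)$ is injective, hence bijective by minimality, and the preimage $w_t$ of $w_0$ tends to $w_0$. Since $T_\nabla w_t = -t[B(v),w_t]$ and the range is closed, $[B(v),w_0]$ lies in the range of $T_\nabla$. By complex linearity, this holds for all smooth $\End\E$-valued $1$-forms $B$.

Choose a small coordinate ball $U$ with orthonormal frames of $TM$ and $\E$. Let $\phi$ be a non-zero linear function of the coordinates, and let $f := \chi(x)\ell(v)[b,w_0]$, with $\chi \in C_c^\infty(U)$, $\ell \in \Lin$ and $b$ a constant matrix. There are $z_k \in \mc{D}$, orthogonal to $\mc{Z}(\nabla)$, with $T_\nabla z_k = e^{ik\phi}f$. As $k \to \infty$, the right-hand side tends weakly to $0$ in $\mc{Y}$. So $z_k$ is bounded in $H^1$ and tends to $0$ in $L^2$. Lemma \ref{lem:test} with $\eta(t) = e^{ikt}$ gives in the limit
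\[
|\langle f,\psi\rangle| \leq C\|(X\phi)\psi\|
\]
for all $\psi$ as in that lemma. As in \eqref{eq:riesz}, there is $q \in L^2$ such that $f - (X\phi)q$ is linear.

Now $X\phi = d\phi_x(v)$. Let $\phi$ run over the linear functions with rational coefficients, and $\ell,b$ over bases. Lemma \ref{lem:sphere} shows that $[b,w_0(x,\cdot)]$ is constant for almost every $x$. Its mean is zero, so $w_0$ is scalar-valued. Lemma \ref{lem:linear}(1) for the trivial line bundle, with $f = 0$ and $F = 0$, then gives $w_0 = 0$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $\nabla_0$ be infinitesimally rigid and $\nabla_k \to \nabla_0$ in $C^1$. Let $u_k$ be non-trivial conjugacies from $\nabla_k$ such that $K_{u_k} \to K$ uniformly. Then $K$ is not scalar-valued.
\end{lemma}

\begin{proof}
Suppose that it is. Since $K$ is continuous, $\det K = 1$ and $K(x,v,v) = 1$, we get $K = 1$. Hence $u_k - \overline{u}_k \to 0$ uniformly. Put
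\[
\eps_k := \|u_k - \overline{u}_k\| > 0, \qquad w_k := \eps_k^{-1}\,\overline{u}_k^{\,*}(u_k - \overline{u}_k) \in C^\infty(SM,\End\E).
\]
Then $\overline{w}_k = 0$ and $\|w_k\| \to 1$. By \eqref{eq:mean} and Corollary \ref{cor:apriori}(2), $\|D\overline{u}_k\| \leq \|Du_k\| \leq C\eps_k$, so $w_k$ is bounded in $H^1$. For the connection induced by $\nabla_k$,
\[
\X w_k = \eps_k^{-1}(\X\overline{u}_k)^*(u_k - \overline{u}_k) - \eps_k^{-1}\,\overline{u}_k^{\,*}\X\overline{u}_k.
\]
The first term tends to $0$ in $L^2$ and the second is linear. A subsequence of $w_k$ therefore converges in $L^2$ to an element of $\mc{Z}(\nabla_0)$ of norm one, a contradiction.
\end{proof}

\subsection{The non-linear problem}

Fix $\nabla_0 \in \mc{A}_\E$. Call a pair $(\nabla,u)$ \emph{admissible} if $\|\nabla - \nabla_0\|_{C^1} \leq 1$ and $u$ is a non-trivial conjugacy from $\nabla$ to a connection with $\|F'\|_\infty \leq \Lambda$. By Lemma \ref{lem:linear}(2), $\|Du\|_{L^\infty}$ is uniformly bounded over admissible pairs. In particular, the sections $K_u$ are uniformly Lipschitz.

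\begin{lemma}\label{lem:local}
Let $K$ be a uniform limit of such sections, and assume that $K$ is not scalar-valued. Then for some $\eps > 0$, the set
\[
\mc{B}(K) := \{\nabla \mid \text{there is an admissible pair } (\nabla,u) \text{ with } \|K_u - K\|_{L^\infty} < \eps\}
\]
is thin.
\end{lemma}

\begin{proof}
\emph{Step 1: comparing two admissible pairs.} Given $(\nabla,u)$ and $(\tilde\nabla,\tilde u)$, put
\[
B := \tilde\nabla - \nabla, \qquad h := \tilde uu^{-1}, \qquad w := h - \overline{h}, \qquad \Theta := K_{\tilde u} - K_u.
\]
Here $h$ is a homomorphism between the two target bundles, whose connections induce one with curvature at most $2\Lambda$. The Leibniz rule gives $\X h = \tilde uB(v)u^{-1} =: f$. So $\X w - f$ is linear, and $\|f\| + \|\nV f\| \leq C\|B\|$. Moreover,
\[
\Theta(x,v,v') = \tilde u(x,v')^{-1}\big(w(x,v) - w(x,v')\big)u(x,v).
\]
Hence $\|\Theta\| = \sqrt2\|w\|$, and Lemma \ref{lem:linear}(1) gives, uniformly over admissible pairs,
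\begin{equation}\label{eq:upper}
\|Dw\| + \|\Theta\|_{H^1} \leq C(\|B\| + \|\Theta\|).
\end{equation}

\emph{Step 2: a reverse inequality.} We construct $\eps > 0$ and an infinite-dimensional real vector space $L$ of smooth skew-Hermitian $1$-forms such that
\begin{equation}\label{eq:lower}
\|B\| \leq C\big(\|\Theta\| + \dist_{L^2}(B,L)\big)
\end{equation}
whenever $K_u$ and $K_{\tilde u}$ are $\eps$-close to $K$.

Choose $(x_0,v_0)$ such that $K_0 := K(x_0,\cdot,v_0)$ is not scalar-valued, and fix orthonormal frames of $TM$ and $\E$ near $x_0$. Since $K_0(v_0) = 1$, there are skew-Hermitian matrices $b,b'$ such that the real Lipschitz function $f_0 := \langle K_0bK_0^{-1},b'\rangle$ on $\Ss^{n-1}$ is not constant. By Lemma \ref{lem:sphere}, there are real linear forms $\ell,\xi \neq 0$ with $\ell f_0 \notin \xi L^2 + \Lin$. Fix $\phi$ with $d\phi_{x_0} = \xi$, and a small neighbourhood $U$ of $x_0$ as in Lemma \ref{lem:test}.

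Let $\delta > 0$. By \eqref{eq:riesz}, there is a smooth real $\rho \perp \Lin$ with $\int \ell f_0\rho\,dv = 1$ and $\|\xi\rho\| < \delta$. Take $\eps$ small, and a real $\chi \in C_c^\infty(U)$ with $\chi(x_0) = 1$ and small support. By continuity, for all $x \in \supp\chi$,
\begin{equation}\label{eq:frozen}
\|(X\phi)\rho\|_{L^2(S_xM)} \leq \delta, \qquad \int_{S_xM} \ell\rho\,\big\langle K_{\tilde u}(x,v,v_0)\,b\,K_u(x,v,v_0)^{-1},b'\big\rangle\,dv \geq \tfrac12.
\end{equation}
By the coarea formula, there is an open interval $I \ni \phi(x_0)$ such that $\|\eta(\phi)\|_{L^2(\supp\chi)} \leq C_\delta\|\eta(\phi)\chi\|$ for all $\eta \in C_c^\infty(I,\R)$. We let $L$ be the space of the forms $B_\eta := \eta(\phi)\chi\,\ell \otimes b$ for such $\eta$.

Apply Lemma \ref{lem:test} to $w$ and
\[
\psi(x,v) := \chi(x)\rho(v)\,\tilde u(x,v_0)\,b'\,u(x,v_0)^{-1}.
\]
This section is orthogonal to the linear ones on each sphere, and $|\psi| + |D\psi| \leq C_\delta$. By the second inequality in \eqref{eq:frozen},
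\[
|\langle f,\eta(\phi)\psi\rangle| \geq \tfrac12\|\eta(\phi)\chi\|^2 - C_\delta\|B - B_\eta\|\,\|\eta(\phi)\chi\|.
\]
Since $\|B_\eta\|$ is a fixed multiple of $\|\eta(\phi)\chi\|$, Lemma \ref{lem:test} and the first inequality in \eqref{eq:frozen} yield
\[
\|B_\eta\| \leq C\delta\|Dw\| + C_\delta\big(\|w\| + \|B - B_\eta\|\big),
\]
where $C$ does not depend on $\delta$. Insert \eqref{eq:upper}, fix $\delta$ small enough to absorb the term $\delta\|B\|$, and take the infimum over $\eta$. This gives \eqref{eq:lower}.

\emph{Step 3: counting.} By \eqref{eq:upper} and \eqref{eq:lower}, $\|B\| + \|\Theta\|_{H^1} \leq C_1(\|\Theta\| + \dist_{L^2}(B,L))$. By Rellich's theorem, there is an $L^2$-orthogonal projection $P$, of finite real rank $d$, with $\|\Theta\| \leq \|P\Theta\| + C_1^{-1}\|\Theta\|_{H^1}$ for all $\Theta \in H^1$. Hence
\begin{equation}\label{eq:finite}
\|\tilde\nabla - \nabla\| \leq C_1\big(\|PK_{\tilde u} - PK_u\| + \dist_{L^2}(\tilde\nabla - \nabla,L)\big).
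\end{equation}
Suppose that $\mc{B}(K)$ is not thin. Then its $C^1$-closure contains a translate of a $(d+1)$-dimensional cube in $L$. Take a regular grid of $k^{d+1}$ points in it, and approximate each of them within $k^{-2}$ by an element of $\mc{B}(K)$. For large $k$, \eqref{eq:finite} shows that the corresponding $k^{d+1}$ points $PK_u$ are $c/k$-separated, with $c > 0$ independent of $k$. But they lie in a fixed ball of $\R^d$, which holds only $O(k^d)$ such points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
Suppose that the $C^1$-closure of $\mc{B}_\Lambda$ has non-empty $C^\infty$-interior. By Lemma \ref{lem:infinitesimal}, we can choose an infinitesimally rigid $\nabla_0$ in this interior. Let $\mc{K}$ be the set of uniform limits of sequences $K_{u_k}$, where $(\nabla_k,u_k)$ is admissible and $\nabla_k \to \nabla_0$ in $C^1$. It is compact by the Arzel\`a--Ascoli theorem, and none of its elements is scalar-valued by Lemma \ref{lem:gap}. Cover $\mc{K}$ by finitely many of the balls given by Lemma \ref{lem:local}. By compactness again, these balls contain $K_u$ for every admissible pair $(\nabla,u)$ with $\nabla$ in some $C^1$-neighbourhood of $\nabla_0$. In this neighbourhood, $\mc{B}_\Lambda$ is thus contained in a finite union of thin sets. This contradicts the choice of $\nabla_0$.
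\end{proof}

\section{Conjugacies in negative curvature}\label{sec:negative}

In this section, the sectional curvature is $\leq -\kappa_0 < 0$ and $\E$ has rank $r$.

\subsection{Conformal Killing tensors}\label{ss:ckt}

By \cite[Theorem 1.3]{GPSU}, applied on the orientation cover if necessary, a smooth solution of $\X u = 0$ has a finite expansion $u = u_0 + \dots + u_m$ in fibrewise spherical harmonics. If $u_m \neq 0$, we call $m$ its \emph{degree}. We view $u_m$ as a harmonic homogeneous polynomial on $T_xM \otimes \C$. The component of degree $m+1$ of $\X u = 0$ is the twisted conformal Killing equation:
\begin{equation}\label{eq:ckt}
\text{the polynomial } (\nabla_vu_m)(v) \text{ is divisible by } g(v,v).
\end{equation}

We will use the standard fact that \emph{the zero set of $u_m$ in $M$ has measure zero}. Indeed, for $n \geq 3$ the solutions of \eqref{eq:ckt} on Euclidean space with the trivial connection form a finite-dimensional space \cite{DS}. So for some $l \geq 1$, no non-zero solution is a homogeneous polynomial of degree $l$ in $x$. Differentiating \eqref{eq:ckt} $l-1$ times then gives $|\nabla^lu_m| \leq C\sum_{j<l}|\nabla^ju_m|$ on $M$. By Gr\"onwall's lemma, $u_m$ vanishes to infinite order nowhere. Its zero set therefore has no density point.

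\subsection{A bound on the degree}

The bound of \cite[Theorem 4.5]{GPSU} on the degree involves $\|F'\|_\infty$, which we do not control. We replace it by a logarithmic Bochner formula, integrated against a stationary measure in the spirit of Garnett's harmonic measures \cite{Gar}. On surfaces, a bound by integrals of the curvature is given in \cite[Theorem 1.5]{GPSU}.

\begin{prop}\label{prop:degree}
There is $C = C(M,g,r)$ such that every conjugacy from $\nabla$ has degree at most $C(1 + \|F\|_\infty^2)$.
\end{prop}

\begin{proof}
Let $u$ be a conjugacy from $\nabla$ to $\nabla'$, of degree $m \geq 1$.

\emph{Step 1: the curvature of $\nabla'$.} Define an $\End\E'$-valued $1$-form on $M$ by $\theta(y) := \overline{(D_{y^h}u)u^{-1}}$. For vector fields $y,z$ on $M$, the field $W := [y^h,z^h] - [y,z]^h$ is vertical and tensorial in $y,z$. By \eqref{eq:mean}, $d^{\nabla'}\theta(y,z)$ is the mean of
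\[
F'(y,z) - uF(y,z)u^{-1} + (D_Wu)u^{-1} + \big[(D_{y^h}u)u^{-1},(D_{z^h}u)u^{-1}\big].
\]
Corollary \ref{cor:apriori}(2) gives $\|Du\| \leq C\|F\|_\infty$. Therefore
\begin{equation}\label{eq:decomposition}
F' = d^{\nabla'}\theta + G, \qquad \|\theta\|^2 + \|G\|_{L^1} \leq C(1 + \|F\|_\infty^2).
\end{equation}

\emph{Step 2: a differential inequality.} On $FM$, set $s := u_m(x,e_1 + ie_2)$. The vector $e_1 + ie_2$ is null. So \eqref{eq:ckt} and homogeneity give, for $j,k \geq 3$,
\begin{equation}\label{eq:cr}
X_2s = iX_1s, \qquad V_{2j}s = iV_{1j}s, \qquad V_{12}s = -ims, \qquad V_{jk}s = 0.
\end{equation}
A non-zero harmonic polynomial does not vanish identically on the null cone, and orthonormal $2$-frames of $T_xM$ form a connected analytic manifold. By \S\ref{ss:ckt}, $s \neq 0$ almost everywhere.

For $\eps > 0$, put $N := |s|^2 + \eps$, $f := \frac12\log N$ and $\Phi := ss^*/N \in \End\E'$. If $Y_1,Y_2$ are real vector fields with $Y_2s = iY_1s$, then $(Y_1^2 + Y_2^2)s = -i[Y_1,Y_2]s$, where the bracket is the commutator of the covariant derivatives. Hence
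\begin{equation}\label{eq:bochner}
(Y_1^2 + Y_2^2)f = \frac{\re\langle -i[Y_1,Y_2]s,s\rangle}{N} + 2\mathfrak{e}(Y_1), \qquad \mathfrak{e}(Y) := \frac{|Ys|^2}{N} - \frac{|\langle Ys,s\rangle|^2}{N^2}.
\end{equation}
Writing $Ys = \lambda s + s_\perp$ with $s_\perp \perp s$, we have
\[
\mathfrak{e}(Y) = \frac{|s_\perp|^2}{N} + \frac{\eps|\lambda s|^2}{N^2} \geq 0, \qquad Y\Phi = \frac{s_\perp s^* + ss_\perp^*}{N} + \frac{2\eps(\re\lambda)\,ss^*}{N^2}.
\]
In particular, with $\mathfrak{e} := \mathfrak{e}(X_1) = \mathfrak{e}(X_2)$,
\begin{equation}\label{eq:Phi}
|\Phi| \leq 1, \qquad |X_1\Phi|,\ |X_2\Phi| \leq 4\sqrt{\mathfrak{e}}.
\end{equation}
By \eqref{eq:structure} and \eqref{eq:cr}, $-i[V_{1j},V_{2j}]s = -ms$ and
\[
-i[X_1,X_2]s = -i(F'_{12}s - sF_{12}) - mR_{1221}s + Y_0s, \qquad Y_0 := \sum_{j \geq 3}(R_{121j}V_{2j} - R_{122j}V_{1j}).
\]
Here $R_{1221} \leq -\kappa_0$ is a sectional curvature. Consider the operator
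\[
\mc{L} := X_1^2 + X_2^2 + \frac{\kappa_0}{2(n-2)}\sum_{j \geq 3}(V_{1j}^2 + V_{2j}^2) - Y_0
\]
on real functions on $FM$, which depends only on $(M,g)$. Since $Y_0f = \re\langle Y_0s,s\rangle/N$, \eqref{eq:bochner} gives
\begin{equation}\label{eq:subharmonic}
\mc{L}f \geq \frac{\kappa_0m}{2}\,\frac{|s|^2}{N} + 2\mathfrak{e} - \Tr(iF'_{12}\Phi) - \|F\|_\infty.
\end{equation}

\emph{Step 3: integration.} The range of $\mc{L}$ contains no strictly positive function, because $\mc{L}\varphi \leq 0$ at a maximum of $\varphi$. By the Hahn--Banach theorem, some probability measure $\nu$ on $FM$ annihilates this range. We fix it once and for all. As $n \geq 3$, the fields $X_1,V_{1j},V_{2j}$ and their iterated brackets span the tangent bundle of $FM$. By H\"ormander's theorem on sums of squares \cite{Hor}, $\mc{L}^*$ is hypoelliptic, so $\nu$ has a smooth density.

On $FM$, \eqref{eq:decomposition} reads $F'_{12} = X_1(\theta(e_2)) - X_2(\theta(e_1)) + G_{12}$. Integrating by parts and using \eqref{eq:Phi},
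\[
\Big|\int \Tr(F'_{12}\Phi)\,d\nu\Big| \leq 8\int |\theta|\sqrt{\mathfrak{e}}\,d\nu + C\big(\|\theta\|_{L^1} + \|G\|_{L^1}\big) \leq 2\int \mathfrak{e}\,d\nu + C(1 + \|F\|_\infty^2).
\]
Integrating \eqref{eq:subharmonic} against $\nu$ now gives $m\int |s|^2N^{-1}\,d\nu \leq C(1 + \|F\|_\infty^2)$. As $\eps \to 0$, the integral tends to $1$, since $s \neq 0$ almost everywhere.
\end{proof}

\subsection{Conjugacies of bounded degree}

The last ingredient is a dimension count on jets. A count of this kind was used for Killing tensors by Kruglikov and Matveev \cite{KM}.

\begin{prop}\label{prop:jets}
For each $m$, there is a $C^\infty$-open and dense set of $\nabla \in \mc{A}_\E$ such that all conjugacies from $\nabla$ of degree at most $m$ are trivial.
\end{prop}

\begin{proof}
Fix a chart $U$ with orthonormal frames of $TM$ and $\E$, and a point $v_0 \in \Ss^{n-1}$. Write $\nabla = d + A$, with $A_x \in \Lin \otimes\, \mathfrak{u}(r)$, and
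\[
X = \sum_i \xi^i_x(v)\partial_{i} + \sum_{a,b,c}\Gamma_{abc}(x)\,v_a(v_b\partial_{v_c} - v_c\partial_{v_b}),
\]
where $(\xi_x^i)_i$ is a basis of real linear forms. Let $\mc{P}$ be the finite-dimensional space of $r \times r$ matrices of polynomials of degree $\leq m$ on $\Ss^{n-1}$. Given a conjugacy $u$ of degree $\leq m$, trivialize its target by $u(\cdot,v_0)$. Then $u : U \to \mc{P}$ solves
\begin{equation}\label{eq:local}
Xu + A'(v)u - uA(v) = 0, \qquad u(\cdot,v_0) = 1,
\end{equation}
for some skew-Hermitian $1$-form $A'$.

Let $J$ be the space of $k$-jets of $A$ at a point. Its real dimension is $nr^2\binom{n+k}{n}$. Let $\gamma(x)$ be the $k$-jet at $x$ of the coefficients $(\xi^i,\Gamma_{abc})$. Consider all pairs $(\gamma,j)$, where $j \in J$ and $\gamma$ is any $k$-jet of such coefficients with $(\xi^i)$ a basis. Let $\Sigma$ be the set of those pairs for which some $(k+1)$-jet of $u$, with $u(\cdot,v_0) = 1$, and some $k$-jet of $A'$ solve \eqref{eq:local} to order $k$, the value $u_* \in \mc{P}$ of $u$ at the base point being unitary-valued and not scalar-valued. By the Tarski--Seidenberg theorem, $\Sigma$ is semialgebraic; we refer to \cite[Chapter 2]{BCR} for such sets and their dimension.

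\emph{Claim: for $k$ large, all fibres $\Sigma_\gamma \subset J$ have dimension less than $\dim J$.}

Fix $\gamma$ and $u_*$. For a real linear form $\xi \neq 0$, consider the linear map
\[
\sigma(z,a,a') := \xi z + a'u_* - u_*a, \qquad z \in \mc{P},\ z(v_0) = 0, \quad a,a' \in \Lin \otimes\, \mathfrak{u}(r).
\]
An element of $\ker\sigma$ is determined by $a$. Indeed, if $a = 0$, then $a'$ vanishes on $\ker\xi$, so $a' = \xi c$ and $z = -cu_*$ for a constant matrix $c$, and $z(v_0) = 0$ forces $c = 0$. Next, if $\sigma(z,\ell b,a') = 0$, then the entries of $\ell\,u_*bu_*^{-1}$ lie in $\xi L^2 + \Lin$. For some $b \in \mathfrak{u}(r)$, the function $u_*bu_*^{-1}$ is not constant. By Lemma \ref{lem:sphere}, we can thus choose $\xi$ so that some $a$ does not occur in $\ker\sigma$. Then $\dim\ker\sigma \leq nr^2 - 1$.

After a linear change of the coordinates $x$, we have $\xi^1 = \xi$ at the base point. Prescribe the derivatives $\partial^\mu u$ with $\mu_1 = 0$ and $|\mu| \leq k+1$. This takes $O(k^{n-1})$ parameters. Order the multi-indices $\mu$ with $|\mu| \leq k$ first by $|\mu|$ and then by $\mu_1$. Applying $\partial^\mu$ to \eqref{eq:local} expresses
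\[
\sigma(\partial^\mu\partial_1u,\ \partial^\mu A,\ \partial^\mu A')
\]
in terms of the prescribed derivatives and of the triples with earlier indices. Indeed, for $i \geq 2$ the derivative $\partial^\mu\partial_iu$ is either prescribed, or equal to $\partial^{\mu'}\partial_1u$ with $|\mu'| = |\mu|$ and $\mu_1' = \mu_1 - 1$. Each triple therefore adds at most $nr^2 - 1$ parameters. Letting $u_*$ vary, we obtain
\[
\dim\Sigma_\gamma \leq (nr^2 - 1)\binom{n+k}{n} + C(n,r,m)\,k^{n-1},
\]
which proves the claim.

Fix such a $k$ and let $Z$ be the real Zariski closure of $\gamma(U)$. By the claim, $\Sigma \cap (Z \times J)$ has smaller dimension than $Z \times J$, and so does its Zariski closure. Hence some polynomial $p$ vanishes on the first set but not on the second. Since $\gamma(U) \times J$ is Zariski dense in $Z \times J$, there is $x_0 \in U$ with $p(\gamma(x_0),\cdot) \not\equiv 0$. The condition $p(\gamma(x_0),j^k_{x_0}A) \neq 0$ defines an open and dense subset of $\mc{A}_\E$.

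Let $\nabla$ satisfy it, and let $u$ be a conjugacy from $\nabla$ of degree $\leq m$. For $x$ near $x_0$, we have $(\gamma(x),j_x^kA) \notin \Sigma$, so $K_u(x,\cdot,v_0)$ is scalar-valued. By Corollary \ref{cor:apriori}(3) and continuity, it equals $1$. Thus all components of $u$ of positive degree vanish on an open subset of $M$. By \S\ref{ss:ckt}, $u$ has degree zero.
\end{proof}

\section{Injectivity and non-injectivity of the primitive trace map}\label{sec:proofs}

\subsection{The generic results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The projection $\mc{A}_\E \to \A_\E$ is continuous and open, so we may work in each $\mc{A}_\E$.

(1) Let $\mc{B}$ be the set of connections admitting a non-trivial conjugacy to some $\nabla'$ with $\|F'\|_\infty \leq \|F\|_\infty$. On the $C^1$-open set $\{\|F\|_\infty < \Lambda\}$ it is contained in $\mc{B}_\Lambda$, so it is thin by Proposition \ref{prop:thin}. The complement of its $C^1$-closure is gauge-invariant, and as $\E$ varies these sets define a $C^1$-open and $C^\infty$-dense subset of $\A$. Suppose that two points $[\nabla],[\nabla']$ of this subset have the same traces. By symmetry, we may assume that $\|F'\|_\infty \leq \|F\|_\infty$. Since $\nabla \notin \mc{B}$, the conjugacy given by Theorem \ref{thm:livsic} is trivial, so $[\nabla] = [\nabla']$.

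(2) By Theorem \ref{thm:livsic}, a connection outside the $C^1$-closures of all the $\mc{B}_\Lambda$, $\Lambda \in \mathbb{N}$, is rigid. Apply Proposition \ref{prop:thin} and Baire's theorem in $\mc{A}_\E$.

(3) Any non-empty $C^\infty$-open set contains a smaller one on which $\|F\|_\infty$ is bounded. There, Proposition \ref{prop:degree} bounds the degree of all conjugacies. Proposition \ref{prop:jets} then provides a non-empty open subset consisting of rigid connections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectral}]
Consider the points $\fa = [\nabla]$ which are rigid, infinitesimally rigid, and have only scalar parallel endomorphisms. The last property holds on an open and dense set, since a generic pair $F_{12},F_{13}$ at a given point commutes only with scalars. By Theorem \ref{thm:main} and Lemma \ref{lem:infinitesimal}, these points contain a set of the required kind. For such $\nabla$, a smooth section $w$ of $\End\E$ with $\X w = 0$ satisfies $w - \overline{w} \in \mc{Z}(\nabla) = 0$, so it is a constant scalar.

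Let $\fa'$ be isospectral to $\fa$. We use the Duistermaat--Guillemin trace formula \cite{DG} for connection Laplacians, see \cite[\S1.3]{CL1}. It states that each oriented closed geodesic contributes to the leading singularity of the wave trace, at its length, the trace of its holonomy times a non-zero factor depending only on the geodesic. The two orientations have the same factor and conjugate traces. Hence $\re\T(\fa) = \re\T(\fa')$, that is, $\T(\fa \oplus \overline{\fa}) = \T(\fa' \oplus \overline{\fa'})$. Theorem \ref{thm:livsic} gives a conjugacy between these sums, and shows that $\E$ and $\E'$ have the same rank. One of its blocks $p$, from $\E$ to $\E'$ or to $\overline{\E'}$, is non-zero. Since $\X(p^*p) = 0$, the section $p^*p$ is a positive constant, and a multiple of $p$ is a conjugacy. As $\fa$ is rigid, $\fa' = \fa$ or $\overline{\fa'} = \fa$.
\end{proof}

\subsection{Counterexamples}

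We use the following observation. Let $u$ be a conjugacy from a connection $\nabla^0$ to itself, and let $A,A'$ be skew-Hermitian $1$-forms with
\begin{equation}\label{eq:mechanism}
u(x,v)A_x(v)u(x,v)^{-1} = A'_x(v).
\end{equation}
Then $u$ is a conjugacy from $\nabla^0 + A$ to $\nabla^0 + A'$. We tell connections apart by the gauge-invariant function $|F|^2 := \sum_{a,b}|F_{ab}|^2$ on $M$. For vectors $y,z$ in a Euclidean space, let $y \wedge z$ be the skew-symmetric map $\langle y,\cdot\rangle z - \langle z,\cdot\rangle y$. For skew-symmetric $S$ we have $\langle S,y \wedge z\rangle = 2\langle Sy,z\rangle$, so $\sum_{a,b}\langle R(e_a,e_b),e_a \wedge e_b\rangle = -2\Scal$.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
(1) For a vector field $Y$ on $M$, consider the metric connections $\nabla^t_y := \nabla^{\mathrm{LC}}_y + t\,y \wedge Y$ on $TM$. The reflection $u(x,v) := 1 - 2\langle v,\cdot\rangle v$ is a conjugacy from $\nabla^{\mathrm{LC}}$ to itself, and it anticommutes with $v \wedge Y$. By \eqref{eq:mechanism}, $\T([\nabla^t]) = \T([\nabla^{-t}])$ for all $t$.

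Taking the trace in \eqref{eq:riccati} and integrating over $SM$ gives $\int_M \Scal < 0$. Pick $x_0$ with $\Scal(x_0) \neq 0$, and $Y$ with $Y = 0$ and $\nabla^{\mathrm{LC}}Y = \mathrm{Id}$ at $x_0$. At this point $F^t_{ab} = R(e_a,e_b) - 2t\,e_a \wedge e_b$, so
\[
|F^t|^2(x_0) - |F^{-t}|^2(x_0) = 16\,t\Scal(x_0).
\]
Thus $\nabla^t$ and $\nabla^{-t}$ are inequivalent for all $t \neq 0$.

If $M$ is spin, lift $\nabla^t$ to the spinor bundle. With $\mathbf{c}$ the Clifford multiplication, the spin representation sends $y \wedge z$ to $\frac14[\mathbf{c}(y),\mathbf{c}(z)]$. The unitary map $u(x,v) := \mathbf{c}(v)$ is a conjugacy from the lift of $\nabla^{\mathrm{LC}}$ to itself, and it anticommutes with $[\mathbf{c}(v),\mathbf{c}(Y)]$. The spin representation multiplies $|F^t|^2$ by a positive constant, so we conclude as before.

(2) Let $H$ be a $3$-form on $M$ which is not identically zero, and define skew-symmetric maps $H_y$ by $\langle H_yz,\cdot\rangle = H(y,z,\cdot)$. On $TM \oplus TM \oplus \R$, put $\nabla^0 := \nabla^{\mathrm{LC}} \oplus (\nabla^{\mathrm{LC}} + H) \oplus d$ and
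\[
A^t(y) := (y\cos t,\,y\sin t,\,0) \wedge (0,0,1), \qquad t \in [0,\pi/2].
\]
Since $H_vv = 0$, the sections $(v,0,0)$ and $(0,v,0)$ are $\nabla^0$-parallel along geodesics. The rotation $u_t$ of angle $t$ in the plane they span is therefore a conjugacy from $\nabla^0$ to itself, and $u_tA^0(v)u_t^{-1} = A^t(v)$. By \eqref{eq:mechanism}, $\T([\nabla^0 + A^t])$ does not depend on $t$.

Write $\iota_ty := (y\cos t,y\sin t,0)$. The curvature of $\nabla^0 + A^t$ is
\[
F^t_{ab} = F^{\nabla^0}_{ab} + \iota_te_a \wedge \iota_te_b + 2\sin t\,(0,H_{e_a}e_b,0) \wedge (0,0,1).
\]
Set $|H|^2 := \sum_{a,b}|H_{e_a}e_b|^2$. The last term is orthogonal to the others and contributes $8|H|^2\sin^2t$ to $|F^t|^2$. The curvature $R^H$ of $\nabla^{\mathrm{LC}} + H$ satisfies $R^H_{abab} = R_{abab} + |H_{e_a}e_b|^2$, whence
\[
\sum_{a,b}\langle F^{\nabla^0}_{ab},\iota_te_a \wedge \iota_te_b\rangle = -2\Scal + 2|H|^2\sin^2t.
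\]
Altogether, $|F^t|^2 = |F^0|^2 + 12|H|^2\sin^2t$. So the connections $\nabla^0 + A^t$ are pairwise inequivalent.
\end{proof}

\subsection{Small curvature}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $u$ be a conjugacy from $\nabla$. Combining \eqref{eq:coercive}, Corollary \ref{cor:apriori}(1) and the Poincar\'e inequality $(n-1)\|u - \overline{u}\|^2 \leq \|\nV u\|^2$, we get
\[
\kappa\|\nV u\|^2 \leq \frac{2\|F\|_\infty}{\sqrt{n-1}}\|\nV u\|^2.
\]
If $\|F\|_\infty < \frac12\kappa\sqrt{n-1}$, then $u$ is trivial. So $[\nabla]$ is rigid by Theorem \ref{thm:livsic}.

For sharpness, take a closed hyperbolic spin manifold of dimension $n$. These exist because every closed hyperbolic manifold has a stably parallelizable finite cover \cite{Sul}. Here $\kappa = 1$, and the spinor bundle has curvature $F_{1j} = \frac12\mathbf{c}(e_1)\mathbf{c}(e_j)$, so $\|F\|_\infty = \frac12\sqrt{n-1}$. By Theorem \ref{thm:counter}(1), this connection is a $C^\infty$-limit of non-rigid ones.
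\end{proof}

\begin{thebibliography}{GPSU16}

\bibitem[BCR98]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CL25]{CL1} M. Ceki\'c and T. Lefeuvre, \emph{The holonomy inverse problem}, J. Eur. Math. Soc. 27 (2025), 2187--2250; arXiv:2105.06376.

\bibitem[CLa]{CL2} M. Ceki\'c and T. Lefeuvre, \emph{Generic dynamical properties of connections on vector bundles}, arXiv:2008.09191.

\bibitem[CLb]{CL3} M. Ceki\'c and T. Lefeuvre, \emph{Generic injectivity of the X-ray transform}, arXiv:2107.05119.

\bibitem[CLc]{CL4} M. Ceki\'c and T. Lefeuvre, \emph{Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, arXiv:2209.11109.

\bibitem[CLd]{CL5} M. Ceki\'c and T. Lefeuvre, \emph{Stability estimates for the holonomy inverse problem}, arXiv:2303.11998.

\bibitem[CS74]{CS} S.-S. Chern and J. Simons, \emph{Characteristic forms and geometric invariants}, Ann. of Math. 99 (1974), 48--69.

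\bibitem[DS11]{DS} N. S. Dairbekov and V. A. Sharafutdinov, \emph{On conformal Killing symmetric tensor fields on Riemannian manifolds}, Siberian Adv. Math. 21 (2011), 1--41.

\bibitem[DG75]{DG} J. J. Duistermaat and V. W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975), 39--79.

\bibitem[Ebe73]{Ebe} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973), 437--463.

\bibitem[Gar83]{Gar} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983), 285--311.

\bibitem[GPSU16]{GPSU} C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. 343 (2016), 83--127.

\bibitem[H\"or67]{Hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

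\bibitem[Kli74]{Kli} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974), 1--13.

\bibitem[KM16]{KM} B. Kruglikov and V. S. Matveev, \emph{The geodesic flow of a generic metric does not admit nontrivial integrals polynomial in momenta}, Nonlinearity 29 (2016), 1755--1768.

\bibitem[Pat09]{Pat09} G. P. Paternain, \emph{Transparent connections over negatively curved surfaces}, J. Mod. Dyn. 3 (2009), 311--333.

\bibitem[Pat13]{Pat13} G. P. Paternain, \emph{Inverse problems for connections}, in Inverse problems and applications: inside out II, MSRI Publ. 60, Cambridge Univ. Press, 2013.

\bibitem[PSU15]{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015), 305--362.

\bibitem[Sha00]{Sha} V. A. Sharafutdinov, \emph{On an inverse problem of determining a connection on a vector bundle}, J. Inverse Ill-Posed Probl. 8 (2000), 51--88.

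\bibitem[Sul79]{Sul} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

\bibitem[Ver92]{Ver} L. B. Vertgeim, \emph{Integral geometry with a matrix weight, and a nonlinear problem of recovering matrices}, Soviet Math. Dokl. 44 (1992), 132--135.

\end{thebibliography}

\end{document}
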